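\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\cok}{coker}
\DeclareMathOperator{\tr}{tr}

\newtheorem{defn}{Definition}[section]
\newtheorem{thm}[defn]{Theorem}
\newtheorem{ex}[defn]{Example}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{ques}[defn]{Question}

\title{The range of Putnam's homology for\\ mixing Smale spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We determine which sequences of groups with automorphisms occur as the homology of an infinite mixing Smale space. Each group must be a stationary limit of finitely generated groups, there must be a dominant eigenvalue in degree zero, and the Lefschetz formula must not predict a negative number of orbits. We prove that these conditions suffice. The spaces are factors of shifts of finite type which generalize Putnam's binary factors. We also determine the range of the $K$-groups of the unstable algebra when the stable sets are totally disconnected. The torsion-free case in degree zero proves the Generalized Spectral Conjecture of Boyle and Handelman over the integers.
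\end{abstract}

\section{Introduction}
\label{intro}

Ruelle introduced Smale spaces as topological models of the basic sets of Axiom A diffeomorphisms \cite{Ru}. The totally disconnected ones are the shifts of finite type, and these have a fundamental invariant in Krieger's dimension group. Putnam \cite{Pu:hom} extended it to a sequence of groups $H^s_k(X,\varphi)$, $k\in\Z$, for every non-wandering Smale space. We regard these as modules over $R=\Z[z,z^{-1}]$, with $z$ acting as the automorphism induced by $\varphi$.

In \cite{Pu:bin}, Putnam turned from computing the invariant to prescribing it. From a primitive graph $G$ containing two suitable copies of a graph $H$, he built a mixing Smale space whose homology is the dimension group of $G$ in degree $0$, that of $H$ in degree $1$, and zero otherwise. These groups are torsion-free, and the spectral radius in degree $0$ is more than twice that in degree $1$. Hume and Whittaker \cite{HW} placed these spaces among the limit spaces of Katsura's self-similar actions. Further phenomena are known from particular families. Torsion occurs in the $K$-theory of one-dimensional solenoids \cite{Th} and in the homology of solenoids over flat manifolds \cite{CD}, and negative degrees occur for algebraic systems \cite{PY4}. As for restrictions, the homology has finite rank and satisfies a Lefschetz formula \cite{Pu:hom}, and the $K$-groups have finite rank \cite{PY3}.

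Our goal is to find the exact range. Call an $R$-module \emph{stationary} if it is the limit of a system $V\xrightarrow{\gamma}V\xrightarrow{\gamma}\cdots$, with $V$ a finitely generated abelian group and $z^{-1}$ acting as $\gamma$. Its \emph{spectrum} is the list of eigenvalues of $z^{-1}$ on its tensor product with $\C$.

\begin{defn}
\label{intro:10}
A sequence of $R$-modules $(M_k)_{k\in\Z}$ is \emph{admissible} if it satisfies the following.
\begin{enumerate}
\item[(A1)] Each $M_k$ is stationary, and all but finitely many are zero.
\item[(A2)] Some real $\lambda>1$ occurs once in the spectrum of $M_0$, and all other members of the spectra of the $M_k$, $k\in\Z$, have modulus less than $\lambda$.
\item[(A3)] For all $n\geq1$, with $\mu$ the M\"obius function,
\[
\sum_{d\mid n}\mu(n/d)\sum_k(-1)^k\tr(z^{-d}\mid M_k\otimes\Q)\geq0.
\]
\end{enumerate}
\end{defn}

\newtheorem*{thmA}{Theorem~\ref{real:10}}
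\begin{thmA}
A sequence $(M_k)$ is the homology of an infinite mixing Smale space if and only if it is admissible. If also $M_k=0$ for $k<0$, the space can be chosen with totally disconnected stable sets. If $M_k=0$ for $k\neq0$ and $M_0$ is torsion-free, it can be chosen to be a shift of finite type.
\end{thmA}

The automorphism itself is realized, not just a power of it. No spectral gap beyond (A2) is needed, and the space need not have fixed points. Away from degree zero there is no constraint but (A1).

\newtheorem*{corB}{Corollary~\ref{real:20}}
\begin{corB}
Any stationary modules $M_k$, $k\neq0$, all but finitely many zero, are the homology in non-zero degrees of a mixing Smale space.
\end{corB}

Even for shifts of finite type the theorem appears to be new. Kim, Ormes and Roush \cite{KOR} found the possible non-zero spectra of primitive integer matrices. The Generalized Spectral Conjecture of Boyle and Handelman \cite{BH91,BH93} asserts that nothing else restricts the shift equivalence class. Over $\Z$ it was known in special cases, such as that of rational integer eigenvalues; see \cite[Section 4]{BS}.

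\newtheorem*{corC}{Corollary~\ref{real:30}}
\begin{corC}
Let $B$ be a square integer matrix with a simple positive eigenvalue exceeding the moduli of all the others. If $\sum_{d\mid n}\mu(n/d)\tr B^d\geq0$ for all $n\geq 1$, then $B$ is shift equivalent over $\Z$ to a primitive matrix.
\end{corC}

The $K$-theory computation of \cite{Pu:bin} extends in the same way. Here $U(X)$ is the $C^*$-algebra of unstable equivalence.

\newtheorem*{thmD}{Theorem~\ref{k:10}}
\begin{thmD}
A pair of $R$-modules is $(K_0(U(X)),K_1(U(X)))$ for some infinite mixing Smale space $X$ with totally disconnected stable sets if and only if it is admissible when placed in degrees $0$ and $1$.
\end{thmD}

Section \ref{prelim} collects background. Section \ref{constr} replaces Putnam's binary expansion by substitutions on branched one-dimensional tiles, several of which may run at once, forwards or backwards in time. This part draws on the border-forcing substitutions of tiling theory \cite{AP}. Section \ref{smale} shows that the result is a Smale space. Section \ref{hom} computes its homology and proves that admissibility is necessary. Section \ref{series} concerns Harbater's ring of convergent integer Laurent series \cite{Ha}. A division algorithm in this ring lets us pass from a determinant to a module by an arbitrarily small perturbation. Section \ref{real} assembles the examples, and section \ref{k} treats $K$-theory.

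\section{Preliminaries}
\label{prelim}

The limit of $(V,\gamma)$ is the cokernel of $1-z\gamma$ on $R\otimes V$. A module is stationary exactly when it is finitely generated and $z^{-1}$ satisfies a monic integer polynomial on it. Indeed, one may then take for $V$ the $\Z[z^{-1}]$-span of the generators. As $R$ is Noetherian, stationary modules are closed under submodules, quotients and extensions. The torsion subgroup $T$ of a stationary module $M$ is finite, and $M/T\cong\cok(I-zB)$ for a square integer matrix $B$. We put $P_M=\det(I-zB)$.

A graph $G$ is finite and directed, with initial and terminal vertex maps $i,t$ and edge shift $(X_G,\sigma)$. Its dimension group $D^s(X_G)$ is the limit of $\Z G^0$ under
\[
\gamma[v]=\sum_{t(e)=v}[i(e)].
\]
Here $[v]$ is the class of the set of paths with one fixed future starting at $v$. Vertices on no bi-infinite path do not affect the limit. A graph homomorphism $\theta$ is \emph{left-covering} if it is bijective on the edges entering each vertex, and \emph{right-covering} if it is bijective on those leaving each vertex. In the first case it induces an $s$-bijective map, that is, one bijective on each stable set, and the map on $D^s$ is $[v]\mapsto[\theta v]$. In the second it induces a $u$-bijective map, and the contravariant map on $D^s$ is $[v]\mapsto\sum_{\theta w=v}[w]$. For a conjugacy, the covariant and contravariant maps are inverse to each other \cite[Chapters 2 and 3]{Pu:hom}.

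We use the definition of a Smale space in \cite{Pu:bin,Pu:hom}. An expansive homeomorphism of a compact metric space is a Smale space, for a suitable metric, if for every $\epsilon>0$ the $\epsilon$-stable set of $x$ meets the $\epsilon$-unstable set of $y$ whenever $x,y$ are close enough \cite{Fr,Re}. Fibred products of Smale spaces are Smale spaces.

Let $(X,\varphi)$ be mixing. An \emph{$s/u$-bijective pair} consists of an $s$-bijective factor map $Y\to X$ and a $u$-bijective factor map $Z\to X$. Here $Y$ and $Z$ are Smale spaces, $Y$ has totally disconnected unstable sets and $Z$ has totally disconnected stable sets. Both maps are boundedly finite-to-one. The fibred product $\Sigma_{l,m}$ of $l+1$ copies of $Y$ and $m+1$ copies of $Z$ is a shift of finite type. It has a presenting graph on which the permutations of the copies act as automorphisms. We use three facts from \cite[Chapters 4--6]{Pu:hom}; the first is completed in \cite{Pr}.
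\begin{enumerate}
\item $H^s_*(X,\varphi)$ is the homology of the double complex $D^s(\Sigma_{l,m})$, graded by $l-m$. Its differentials are the alternating sums of the maps induced by deleting one entry.
\item It is also the homology of a reduced complex with finitely many non-zero terms. The $(0,0)$ term is $D^s(\Sigma_{0,0})$. The $(l,m)$ term is a subquotient of $D^s(\Sigma_{l,m})$ on which the permutations act by their signs.
\item The number of fixed points of $\varphi^n$ is $\sum_k(-1)^k\tr(z^{-n}\mid H^s_k\otimes\Q)$.
\end{enumerate}

\section{Construction}
\label{constr}

\begin{defn}
\label{constr:10}
A \emph{tile set} $K$ consists of a finite non-empty set $\mathcal T$ of \emph{tiles} and a finite set $\mathcal P$ of \emph{labels}, with a free involution $p\mapsto\bar p$. Each tile has finitely many \emph{ends}, and each end has a label. In all, as many ends are labelled $p$ as $\bar p$. For each pair $\{p,\bar p\}$ there is one distinguished tile, called an \emph{arc}, having exactly two ends, labelled $p$ and $\bar p$.
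\end{defn}

The \emph{point} is the tile set with one tile and no labels. The \emph{circle} is the tile set whose only tile is an arc.

\begin{defn}
\label{constr:20}
A \emph{substitution} $s:K\to K'$ consists of the following.
\begin{enumerate}
\item For each label $p$, a finite set $s(p)$ whose elements carry labels of $K'$. The set $s(\bar p)$ is the same, with the opposite labels.
\item For each tile $a$, a finite family $s(a)$ of copies of tiles of $K'$.
\item For each end $f$ of $a$, with label $p$, and each $c\in s(p)$, an end in $s(a)$ with the label of $c$, called the \emph{child} of $f$ with index $c$. These are all distinct and are the \emph{outer} ends of $s(a)$.
\item A pairing of the remaining, \emph{inner}, ends of $s(a)$, in which paired ends have opposite labels.
\end{enumerate}
It is \emph{tame} if children of ends of arcs lie on arcs, and the children of any one end lie on distinct members of $s(a)$. It is \emph{separating} if every outer end lies on an arc and no member of any $s(a)$ has two outer ends. It is \emph{full} if it is separating and every $s(a)$ contains every tile of $K'$.
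\end{defn}

Substitutions compose in the evident way. A separating substitution is tame, and it remains separating when preceded by any substitution or followed by a tame one. Call $s:K\to K$ \emph{regular} if it is tame, some power is separating, no $s(a)$ is empty and every tile occurs in some $s(a)$.

Let $C^*(K)$ be the complex $\Z\mathcal T\to\Z\mathcal P/(p+\bar p)$, in degrees $0$ and $-1$, which sends a tile to the sum of the labels of its ends. Let $C_*(K)$ be its dual, in degrees $1$ and $0$. Replacing $a$ and $p$ by the sums of the members of $s(a)$ and $s(p)$ is a chain map $C^*(K)\to C^*(K')$, because inner ends cancel. Its transpose maps $C_*(K')$ to $C_*(K)$. Let $\omega$ denote the chain map which is zero on labels and sends each tile to the sum of all tiles of $K'$, and also its transpose. It comes from a full substitution with every $s(p)$ empty.

\begin{lemma}
\label{constr:30}
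If $\phi:C^*(K)\to C^*(K')$ is a chain map, then $\phi+m\omega$ is induced by a full substitution for all large $m$.
\end{lemma}

\begin{proof}
Choose $s(p)$ with label sum $\phi(p)$, and let $s(a)$ be the family $(\phi+m\omega)(a)$. For large $m$ it contains every tile, and enough arcs to give each outer end its own. Since $\phi+m\omega$ is a chain map, the labels of the remaining ends sum to zero. So these ends can be paired.
\end{proof}

The next lemma gives substitutions with prescribed homology and no short cycles.

\begin{lemma}
\label{constr:40}
Let $\Lambda=R/(z^N-1)$ and let $\partial:\Lambda^a\to\Lambda^c$ be a module map. There is a regular substitution on a tile set $K$, inducing $\gamma$ on $C_*(K)$, with these properties.
\begin{enumerate}
\item $H_1=\ker\partial$, and $H_0$ has an invariant subgroup $\cok\partial\oplus\Lambda^c$. On both, $\gamma=z^{-1}$.
\item The quotient of $H_0$ by this subgroup is free, and on it $\det(1-z\gamma)=(1-2z^N)^a$.
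\item The alternating trace of $\gamma^n$ is zero unless $N\mid n$, and has modulus at most $(a+2c)N2^{n/N}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The labels are the monomial $\Z$-basis elements $p$ of $\Lambda^a$ and their opposites. Besides the arcs, take two tiles $y^+,y^-$ for each monomial basis element $y$ of $\Lambda^c$. If $y$ has coefficient $n$ in $\partial p$, give $y^+$ exactly $|n|$ ends, labelled $p$ if $n>0$ and $\bar p$ if $n<0$. Give $y^-$ the opposite ends. The differential of $C_*(K)$ is $x\mapsto(\partial x,-\partial x,0)$, the last component being in the span of the arcs.

Multiplication by $z$ permutes the labels and tiles freely. Let $s(p)=\{zp\}$. Let $s(y^\pm)$ be $(zy)^\pm$ with an arc paired to each of its ends, the far ends of these arcs being outer. Send an arc $w$ to $zw$, except that one arc in each orbit is sent to two copies of $zw$ joined end to end. After one step all outer ends lie on arcs, and after $N$ more they lie on distinct arcs. So $s$ is regular. The tiles $y^\pm$ span a $\gamma$-invariant subgroup, on which $\gamma=z^{-1}$. On the quotient, $\gamma$ consists of $a$ cycles of length $N$ and weight $2$. The three statements follow.
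\end{proof}

\begin{defn}
\label{constr:50}
A \emph{tile system} consists of a finite set $J=J^+\sqcup J^-$ of coordinates, a graph $\Gamma$, tile sets $K^j_v$ for $v\in\Gamma^0$, $j\in J$, and tame substitutions
\[
s_e^j:K^j_{i(e)}\to K^j_{t(e)}\quad(j\in J^+),\qquad s_e^j:K^j_{t(e)}\to K^j_{i(e)}\quad(j\in J^-),
\]
for $e\in\Gamma^1$. For some $n_0$, all composites along paths of length $n_0$ must be separating. Put $C^j_v=C_*(K^j_v)$ for $j\in J^+$ and $C_v^j=C^*(K^j_v)$ for $j\in J^-$. We require $C^j_v$ to have free homology, except possibly in one distinguished coordinate $0\in J^+$.
\end{defn}

By the K\"unneth theorem, the homology of $\bigotimes_jC^j_v$ is naturally
\[
H(v)=\bigotimes_jH(C^j_v)=\bigoplus_{S\subseteq J}H_S(v).
\]
The summand of \emph{type} $S$ uses the non-zero degree in exactly the coordinates of $S$, so its degree is $\deg S=|S\cap J^+|-|S\cap J^-|$. Each edge gives a type-preserving map $\gamma_e:H(t(e))\to H(i(e))$.

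We allow an edge to have a length $|e|\geq1$. This stands for a path of $|e|$ edges, all but the first carrying identity substitutions. The \emph{matrix} of the system is
\[
A=\sum_ez^{|e|}\gamma_e=\bigoplus_SA_S,\quad\text{acting on }R\otimes\bigoplus_vH(v).
\]
Eliminating the intermediate vertices shows that $\cok(I-A)$ is the same whether or not the edges are subdivided.

Given two vertices $v,w$ with their tile sets, call a type-preserving map $H(w)\to H(v)$ \emph{positive} if it is a finite, possibly empty, sum of maps $\gamma_e$ in which every $s_e^j$ is full. The tensor product of the maps $\omega$ is positive; we denote it by $\omega$ too. It vanishes on all types but $\emptyset$. Write $|\delta|$ for the word length of $\delta$ with respect to a fixed finite generating set of the group of type-preserving maps.

\begin{lemma}
\label{constr:60}
There is an integer $C$, depending on $v$ and $w$, such that $m\omega+\delta$ is positive whenever $m\geq C|\delta|$.
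\end{lemma}

\begin{proof}
It suffices to find one $m$ for each $\delta$ in a symmetric generating set. Only one coordinate has torsion, so the group is generated by tensor products of graded maps in the separate coordinates. Each of these maps is induced by a chain map, as the complexes are free. So Lemma \ref{constr:30} settles the case of one coordinate. The general case follows by induction from the identity
\begin{multline*}
3m^2\omega\otimes\omega+x\otimes y=(m\omega+x)\otimes(m\omega+y)\\
+(m\omega-x)\otimes m\omega+m\omega\otimes(m\omega-y).
\end{multline*}
\end{proof}

\section{Smale spaces}
\label{smale}

Fix a tile system with its edges subdivided. We first treat one coordinate in $J^+$ and omit it from the notation.

For $l\geq0$ we define a graph $G_l$ mapping to $\Gamma$. Its vertices over $v$ are the tiles of $K_v$ and the \emph{words}, which are the non-constant tuples $(p_0,\ldots,p_l)$ with entries in one pair $\{p,\bar p\}$. Over an edge with substitution $s$, it has
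\begin{enumerate}
\item for each member of $s(a)$, an edge from the tile $a$ to the tile of which that member is a copy;
\item for each inner end of $s(a)$ labelled $p_0$, an edge from $a$ to each word with first entry $p_0$;
\item for each $c\in s(p_0)$, an edge from the word $(p_0,\ldots,p_l)$ to the word whose $k$th entry is the label of $c$ in $s(p_k)$.
\end{enumerate}

Put $\Sigma=X_{G_0}$. A point $x$ of $\Sigma$ is a sequence of tiles, each a chosen member of the substitute of the one before. A \emph{thread} of $x$ is a sequence of ends of these tiles, infinite to the right, each a child of the one before, which cannot be extended to the left. An end has at most one parent, so by separation $x$ has at most one thread.

If $x$ has a thread, we define its \emph{partner} $x'$, over the same path of $\Gamma$. If the thread has a first end, that end is inner. We then keep the past of $x$, start from the end paired with it, and take children with the same indices as in the thread of $x$. If the thread is bi-infinite, it lies on arcs. We then use the other ends of these arcs and the same indices, which is consistent by tameness. In both cases $x'$ has a thread with the opposite labels, and $x''=x$. In particular, $x$ and $x'$ are not stably equivalent.

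Let $\pi:\Sigma\to X$ be the quotient map identifying partners. Let $\Sigma_l$ be the set of $(l+1)$-tuples of points with the same image.

\begin{lemma}
\label{smale:10}
$\Sigma_l$ is conjugate to $X_{G_l}$. The map $d_k:\Sigma_l\to\Sigma_{l-1}$ which deletes the $k$th entry is $\theta_2\theta_1^{-1}$, for graph homomorphisms
\[
G_l\xleftarrow{\ \theta_1\ }\widehat G\xrightarrow{\ \theta_2\ }G_{l-1}
\]
over $\Gamma$, where $\theta_1$ is right-covering and induces a conjugacy and $\theta_2$ is left-covering.
\end{lemma}

\begin{proof}
A constant tuple is a path through tiles. For a non-constant tuple, record the common path until the threads begin, and afterwards their labels and indices. This is a bijection onto $X_{G_l}$. Its inverse is a sliding block code. Indeed, the current end of a thread is found by following children if the thread began in the last $n_0$ steps. Otherwise it is an end of an arc and is determined by its label.

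Consider the words which become constant when the $k$th entry is deleted. Edges of the third kind neither enter nor leave this class. Form $\widehat G$ from $G_l$ by replacing each such word, with constant value $p$ say, by the set of all ends labelled $p$. Join each end to its children, and each tile $a$ to the inner ends of $s(a)$. The map $\theta_1$ back to $G_l$ is right-covering, and it induces a conjugacy by the previous paragraph.

Let $\theta_2$ send an end to its tile, fix the tiles, and delete the $k$th entry of the other words. Let $f$ be an end of a tile $a'$. In each copy of $a'$ in a family $s(a)$, the end $f$ is either inner or the child of exactly one end of $a$. So the edges entering $f$ correspond to those entering $a'$. At the other vertices the same property is immediate, and $\theta_2$ is left-covering.
\end{proof}

\begin{prop}
\label{smale:20}
$X$ is a Smale space and $\pi$ is $s$-bijective.
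\end{prop}

\begin{proof}
The relation $\Sigma_1$ is closed, so $X$ is compact and metrizable. By compactness, for each $m$, if $\pi x$ and $\pi y$ are close enough then $(x,y)$ agrees on $[-m,m]$ with a pair $(x^1,y^1)\in\Sigma_1$. As $\Sigma_1$ is of finite type, $X$ is expansive.

Let $y^2$ have the past of $y$ and the future of $y^1$. By Lemma \ref{smale:10} there is $(x^2,y^2)\in\Sigma_1$ agreeing with $(x^1,y^1)$ on $[c-m,\infty)$, where $c$ is a constant. Let $w$ have the past of $x^2$ and the future of $x$. Then $w$ agrees with $x$ on $[c-m,\infty)$. On $(-\infty,m]$, $w$ agrees with $x^2$ and $y^2$ agrees with $y$. Since $\pi x^2=\pi y^2$, the point $\pi w$ lies in small local stable and unstable sets of $\pi x$ and $\pi y$ respectively. So $X$ is a Smale space.

We saw that $\pi$ is injective on stable sets. If $\pi x$ and $\pi y$ are stably equivalent, then $(x,y)$ is stably equivalent to a point of $\Sigma_1$, again because $\Sigma_1$ is of finite type. The second projection of $\Sigma_1$ is $s$-bijective, so that point can be taken of the form $(\tilde x,y)$. Then $\tilde x$ is stably equivalent to $x$ and $\pi\tilde x=\pi y$.
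\end{proof}

Now restore the coordinates. For $j\in J^+$ we have built $\Sigma^j\to X^j\to X_\Gamma$. For $j\in J^-$ we make the same construction over the opposite graph and reverse time, so that $\Sigma^j\to X^j$ is $u$-bijective.

\begin{defn}
The \emph{Smale space of the tile system} is the fibred product $X$ of the $X^j$ over $X_\Gamma$. When $J$ is empty it is $X_\Gamma$.
\end{defn}

Replacing $X^j$ by $\Sigma^j$ for $j\in J^+$ gives a space $Y$, and doing so for $j\in J^-$ gives a space $Z$. These form an $s/u$-bijective pair for $X$, because an $s$-bijective or $u$-bijective map is a homeomorphism on the corresponding sets \cite[Section 2.5]{Pu:hom}. The shift $\Sigma_{l,m}$ is presented by the fibred product over $\Gamma$ of the graphs $G^j_l$, $j\in J^+$, and the opposites of the graphs $G^j_m$, $j\in J^-$. If $J^-$ is empty, then $X$ has totally disconnected stable sets.

\begin{ex}
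Putnam's space $X_\xi$ \cite{Pu:bin} is a case of $J=J^+=\{1\}$, with $\Gamma$ his graph $G_\xi$. The vertices of $H$ carry circles and the others carry points. The edges of $H$ replace the arc by two arcs joined end to end, and the other edges carry $\omega$.
\end{ex}

\section{Homology}
\label{hom}

\begin{thm}
\label{hom:10}
If the Smale space $X$ of a tile system is mixing, then
\[
H^s_k(X)\cong\bigoplus_{\deg S=k}\cok(I-A_S)
\]
as $R$-modules.
\end{thm}

\begin{proof}
Subdivide the edges. For a tile set $K$, let $N_l(K)$ be the free abelian group on its tiles and its words of length $l+1$. Make $N_\bullet(K)$ a simplicial group as follows. Faces and degeneracies fix tiles, and delete or repeat an entry of a word. A constant tuple $(p,\ldots,p)$ is read as the sum, over all ends labelled $p$, of the tiles carrying them. Counting the edges of $G_l$ over an edge $e$ gives a map $N_\bullet(K_{t(e)})\to N_\bullet(K_{i(e)})$. By Lemma \ref{smale:10} and the formulas of section \ref{prelim}, this map commutes with the faces, and the faces are the maps which $d_k$ induces on vertices. It clearly commutes with degeneracies.

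The tiles span a constant simplicial subgroup. The quotient is a sum, over the pairs $\{p,\bar p\}$, of the ordered chains of an interval relative to its two vertices. Map $N_\bullet(K)$ to $C_*(K)$ by the identity in degree $0$ and by zero in degrees above $1$. In degree $1$, send tiles to zero and $(\bar p,p)$ to the functional dual to $p$. This chain map is natural for substitutions, and the description just given shows that it is a quasi-isomorphism. The complexes are free and bounded below, so it is a chain homotopy equivalence.

Reversing a graph exchanges left- and right-coverings and transposes all these matrices. Fibred products over $\Gamma$ preserve the properties in Lemma \ref{smale:10}. Hence $D^s(\Sigma_{l,m})$, with its face and coface maps, is the stationary limit of
\[
\bigoplus_v\ \bigotimes_{j\in J^+}N_l(K^j_v)\otimes\bigotimes_{j\in J^-}N_m(K^j_v)^*
\]
under the sum of the maps given by the edges. Apply the Eilenberg--Zilber theorem to the first product, and its dual to the second. The total complex at $v$ is then homotopy equivalent to $\bigotimes_jC^j_v$, naturally for the edge maps. Homology commutes with inductive limits, so $H^s_*(X)$ is the limit of $\bigoplus_vH(v)$ under $\sum_e\gamma_e$.
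\end{proof}

We turn to arbitrary Smale spaces. The Lefschetz formula alone does not give (A2), since large eigenvalues might cancel between even and odd degrees.

\begin{thm}
\label{hom:20}
The homology of an infinite mixing Smale space is admissible, and $\log\lambda$ is its entropy.
\end{thm}

\begin{proof}
Condition (A1) follows from the reduced complex. The sum in (A3) counts the points of least period $n$.

Let $\log\lambda>0$ be the entropy. We recall that $\varphi^n$ has asymptotically $\lambda^n$ fixed points, and that the measure of maximal entropy is unique and has full support \cite[Chapter 7]{Ru}. By expansiveness, a proper closed invariant subset contains only $o(\lambda^n)$ of these points. By \cite{Pu:lift}, there is an almost one-to-one factor map from an irreducible shift of finite type onto $X$ which is the composition of an $s$-resolving and a $u$-resolving map, through an irreducible Smale space. Applying this to $\varphi$ and $\varphi^{-1}$, we get an $s/u$-bijective pair in which, for each of the two maps, some point has a single preimage.

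Let $\pi:Y\to X$ be the $s$-bijective map. If $y,y'$ are close and $\pi y=\pi y'$, then $\pi[y,y']=\pi y$. So $[y,y']=y$, and $y,y'$ are unstably equivalent. If they are periodic, they are equal. Hence there is $\epsilon>0$ such that every periodic point with more than one preimage has its whole orbit in the proper closed set $\{x:\operatorname{diam}\pi^{-1}(x)\geq\epsilon\}$. There are only $o(\lambda^n)$ such points of period $n$. The same holds for $Z\to X$.

It follows that each $\Sigma_{l,m}$ has asymptotically $\lambda^n$ points of period $n$. So $\lambda$ is a simple eigenvalue of its adjacency matrix, and all others have smaller modulus. A graph automorphism fixes the non-negative eigenvector for $\lambda$. If $(l,m)\neq(0,0)$, some transposition acts as $-1$ on the reduced term, so $\lambda$ does not occur there. Thus $\lambda$ occurs exactly once in the reduced complex, in degree $0$, and it survives to the homology. This is (A2).
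\end{proof}

\section{Power series}
\label{series}

Fix $0<r<1$. Let $\cO$ be the ring of series $f=\sum_{n\geq n_1}f_nz^n$ with integer coefficients which converge on $0<|z|<r'$ for some $r'>r$. The norm $\|f\|=\sum|f_n|r^n$ is submultiplicative, and $R$ is dense. Since the coefficients are integers, $\|f\|<r^m$ forces $f_n=0$ for $n\leq m$.

For $f\neq0$, let $\ell(f)$ be the absolute value of its lowest coefficient, and let $N(f)$ be its number of zeros in $0<|z|\leq r$, with multiplicity. The units are the $f$ with $\ell(f)=1$ and $N(f)=0$. The ring $\cO$ is known to be a principal ideal domain, by Harbater's work \cite{Ha}. We need a division algorithm, which we obtain by his method of rounding coefficients.

\begin{lemma}
\label{series:10}
For $a,c\in\cO$ with $a\neq0$, there is $q\in\cO$ such that either $c=qa$ or $(\ell,N)(c-qa)<(\ell,N)(a)$ in the lexicographic order.
\end{lemma}

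\begin{proof}
Let $g$ be the Laurent expansion of $c/a$ at $0$. If $g_n$ is its first non-integer coefficient, take $q=\sum_{k<n}g_kz^k+\lfloor g_n\rfloor z^n$. Then $\ell(c-qa)<\ell(a)$.

Suppose $g$ has integer coefficients. If it has no pole in $0<|z|\leq r$, take $q=g$. Otherwise write the sum of its principal parts at those poles as $h/p$, where $h,p$ are coprime real polynomials, $p(0)=1$ and $\deg h<\deg p$. Consider
\[
g'=\frac hp\exp\Big(p\sum_{n\geq0}c_nz^n\Big).
\]
Choose the real number $c_0$ so that the lowest coefficient of $g'$ is $\pm1$. For $n\geq 1$, the choice of $c_n$ changes the $n$th subsequent coefficient by $\pm c_n$ and leaves the earlier ones alone. So we can choose $c_n\in[0,1)$ successively to make all coefficients integers. The function $g'-h/p$ is holomorphic in the unit disc, so $q=g-g'$ lies in $\cO$. Now $c-qa=g'a$ has the same $\ell$ as $a$, and at most $N(a)-\deg p+\deg h$ zeros.
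\end{proof}

\begin{prop}
\label{series:20}
Let $F$ and $G$ be square matrices of the same size, over $\cO$ and $R$ respectively. Suppose they have the same determinant $P$, with $\ell(P)=1$ and $N(P)\leq1$. Then there are matrices $F'$ over $R$, arbitrarily close to $F$, with $\cok F'\cong\cok G$.
\end{prop}

\begin{proof}
By Lemma \ref{series:10}, the usual algorithm brings each matrix to Smith normal form by adding multiples of rows and columns to others. Each diagonal entry divides the next, so all but the last are units. For a unit $u$, the matrix $\operatorname{diag}(u,u^{-1})$ is a product of elementary matrices. So both $F$ and $G$ reduce to $\operatorname{diag}(1,\ldots,1,P)$, and $F=E_1GE_2$ with $E_1,E_2$ products of elementary matrices over $\cO$. Truncate the off-diagonal entry of each factor. The resulting products are invertible over $R$ and close to $E_1,E_2$.
\end{proof}

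The last step, approximation of elementary factors, is modelled on its use for dense subrings of the reals; see \cite{BS}.

An integer power series $U$ with $U(0)=1$ is uniquely a product $\prod_{n\geq1}(1-z^n)^{o_n(U)}$ with integer exponents. We have
\[
-\log U=\sum_n\tau_n(U)z^n/n,\qquad\tau_n(U)=\sum_{d\mid n}d\,o_d(U).
\]
Let $\cU$ be the group of such series which are units of $\cO$. Call such a series $U\in\cO$ a \emph{Perron series} if all $o_n(U)\geq0$ and its only zero in $|z|\leq r$ is a simple one, at a point $1/\lambda\in(0,r)$. In that case $\tau_n(U)=\lambda^n+O(r^{-n})$ and $o_n(U)\sim\lambda^n/n$.

\begin{lemma}
\label{series:30}
\begin{enumerate}
\item Finite products of the polynomials $1\pm z^n$ are dense in $\cU$.
\item If $U$ is a Perron series and $\|u-1\|$ is small enough, then $Uu$ is a Perron series.
\end{enumerate}
\end{lemma}

\begin{proof}
For $u\in\cU$ we have $o_n(u)=O(r_1^{-n})$ for some $r_1>r$, so its product expansion converges in norm. Also $(1-z^n)^{-1}=\prod_{k\geq0}(1+z^{2^kn})$. This gives the first part.

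If $\|u-1\|\leq\epsilon\leq1/2$, then $u\in\cU$ and $\|\log u\|\leq2\epsilon$, so $|o_n(u)|\leq2\epsilon nr^{-n}$. This is less than $o_n(U)$ beyond some index independent of $\epsilon$. Up to that index, the integers $o_n(u)$ vanish when $\epsilon$ is small.
\end{proof}

Inequalities between series are meant coefficientwise. Factorizations of the following kind are the heart of \cite{KOR}. The short proof here uses a continuous version of the deletion of loops in \cite{BBG}.

\begin{prop}
\label{series:40}
A Perron series can be written as $U=D\,(1-b)(1-f)$, where
\begin{enumerate}
\item $D$ is a finite product of factors $1-z^n$;
\item $b=mz^l+z^{l+1}$ with $m,l\geq1$, and $f\in z^2\Z[[z]]$ with $f\geq0$;
\item for some $\nu>1/r$, the coefficients of $f$ and of $1/(1-b)$ are asymptotic to positive multiples of $\nu^n$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix $\nu_0$ with $\max(1/r,\sqrt\lambda)<\nu_0<\lambda$, and put $m=\lceil\nu_0^l\rceil$. The zero of $1-b$ of least modulus is unique, simple and positive. Call it $1/\nu$; then $\nu\to\nu_0$ as $l\to\infty$. The number $o_n(1-b)$ counts the orbits of length $n$ for a graph with $m$ loops of length $l$ and one of length $l+1$. It is zero for $n<l$, and at most $(l+1)\nu^n/n\leq2\nu^n$ otherwise. So we may fix $l$ with $\nu_0\leq\nu<\lambda$ and
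\[
e_n=o_n(U)-o_n(1-b)\geq0\quad\text{for all }n.
\]
For $n_1\geq2$ put $D=\prod_{n<n_1}(1-z^n)^{e_n}$. Then
\[
1-f=\exp\Big(-\sum_{n\geq n_1}p_nz^n/n\Big),\qquad ne_n\leq p_n\leq\sum_{d\mid n}de_d.
\]
Both bounds are independent of $n_1$ and equal $\lambda^n-\nu^n+o(\nu^n)$.

To prove $f\geq0$, we use real series without constant term. If $0\leq g\leq h$, then
\begin{equation}
\label{eq:delete}
(1-h)e^g=1-h',\qquad h'=(h-g)e^g+\sum_{k\geq2}\frac{k-1}{k!}g^k\ \geq\ h-g.
\end{equation}
Start with $1-h=(1-\lambda z)(1-\nu z)^{-1/2}$. The binomial series gives $h_n\geq c\nu^n/\sqrt n$ for all $n\geq1$, with $c>0$. Apply \eqref{eq:delete} $n_1-1$ times, each time with $g$ the lowest remaining term. We obtain
\[
\exp\Big(-\sum_{n\geq n_1}(\lambda^n-\tfrac12\nu^n)z^n/n\Big)=1-\tilde h,\qquad\tilde h_n\geq c\nu^n/\sqrt n\quad(n\geq n_1).
\]
Put $g=\sum_{n\geq n_1}(\lambda^n-\frac12\nu^n-p_n)z^n/n$. For large $n_1$ its coefficients lie in $[0,\nu^n/n]$, so $0\leq g\leq\tilde h$. Since $1-f=(1-\tilde h)e^g$, one more use of \eqref{eq:delete} gives $f\geq0$.

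Finally, the unique singularity of least modulus of $U/(D(1-b))$, and of $1/(1-b)$, is a simple pole at $1/\nu$. This gives the asymptotics.
\end{proof}

\section{Realizations}
\label{real}

\begin{thm}
\label{real:10}
A sequence $(M_k)$ is the homology of an infinite mixing Smale space if and only if it is admissible. If also $M_k=0$ for $k<0$, the space can be chosen with totally disconnected stable sets. If $M_k=0$ for $k\neq0$ and $M_0$ is torsion-free, it can be chosen to be a shift of finite type.
\end{thm}

Necessity is Theorem \ref{hom:20}. For the converse, let $(M_k)$ be admissible and supported in $[-k_-,k_+]$, with $k_\pm\geq0$ minimal. Take $J^+=\{1,\ldots,k_+\}$ and $J^-=\{-1,\ldots,-k_-\}$. Add the coordinate $0$ to $J^+$ if some $M_k$ has torsion. Assign $M_k$ to the type $\{1,\ldots,k\}$ if $k>0$, to $\{-1,\ldots,k\}$ if $k<0$, and to $\emptyset$ if $k=0$. Assign zero to all other types. Write $M_S$ for the module of type $S$, $T_S$ for its torsion and $P_S=P_{M_S}$.

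We will build a tile system with these coordinates such that $X$ is mixing and $\cok(I-A_S)\cong M_S$ for all $S$. By Theorem \ref{hom:10} this proves all three assertions; the Lefschetz formula shows that $X$ is infinite.

Choose $r\in(1/\lambda,1)$ so that $1/\lambda$ is the only zero of any $P_S$ in $|z|\leq r$. Then $P_S\in\cU$ for $S\neq\emptyset$. Condition (A3) says that
\[
U=\prod_SP_S^{(-1)^{|S|}}
\]
is a Perron series.

In the first two steps we collect vertices, each with its tile sets. We write $V=\bigoplus_vH(v)$ and let $\Phi$ be a block diagonal matrix of series acting on $V$. Each block is of one of two kinds. It may come from a single \emph{special loop}, of any length, whose substitutions are regular. Or it may be a series without constant term which is \emph{positive}, meaning that all its coefficients are positive. At each stage, $\Delta_S$ denotes the determinant of $I-\Phi$ in type $S$, modulo torsion. Coordinates which are not mentioned carry the point.

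\subsection{Torsion}

This step is omitted when there is no torsion. We may therefore use the rest of the proof in the torsion-free case. Let $m\geq2$ annihilate all the $T_S$.

We claim that there are regular substitutions, on tile sets $W$ with free homology, with the following properties. The limit of $H_1$ is $\Z$ with $z=1$, the limit of $H_0\otimes\Z/m$ is zero, and the spectral radius $\lambda'$ on homology is arbitrarily close to $1$.

Let $1/\lambda'$ be the positive zero of $1-mz^l(1+z)$, for large $l$. Choose $r'\in(1/\lambda',1)$ so that there is no other zero in $|z|\leq r'$. Put $e_1=m$, and choose $e_n\in\{0,\ldots,m-1\}$ successively for $n\geq2$ so that $u=\prod(1-z^n)^{e_n}\equiv1\pmod m$. Then $(1-mz^l(1+z))u/(1-z)$ is a Perron series for the radius $r'$. By Lemma \ref{series:30}, it remains one when $u$ is replaced by a long truncation $\tilde u$. So with $P=(1-mz^l(1+z))\tilde u$, the pair $R/(P)$, $R/(1-z)$ in degrees $0,1$ is admissible, and $P\equiv1\pmod m$.

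Realize this pair by a tile system with $J=J^+=\{1\}$. Subdivide its edges, let $W$ be the disjoint union of all its tile sets, and take the union of the substitutions over all edges. This substitution is tame and has a separating power. Its tile graph is primitive, as shown in section \ref{real:pos}, so it is regular. This proves the claim. Transposing shows that $C^*(W)$ has the same properties, with degree $-1$ in place of $1$. Fix $W$ with $r\lambda'^{|J|}<1$.

For each $S$ with $T_S\neq0$, fix a finite presentation of $T_S$ over $R$. Let $N$ be a large integer with $z^N=1$ on $T_S$, and reduce the presentation modulo $z^N-1$. Add a vertex with a special loop of length one. It carries the substitution of Lemma \ref{constr:40} for this presentation in coordinate $0$, and that of $W$ in the coordinates of $S$.

The torsion of $H(v)$ is $T_S\otimes\bigotimes_{j\in S}H(C^j_v)$. Its limit is $T_S$ in type $S$. It is zero in every other type, since $m$ annihilates $T_S$. Thus
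\begin{equation}
\label{eq:tor}
\cok\big(I-\Phi\text{ on }R\otimes V_{\rm tor}\big)\cong\bigoplus_ST_S,\quad\text{type by type}.
\end{equation}
None of the later vertices has torsion.

All eigenvalues at these vertices have modulus at most $2^{1/N}\lambda'^{|J|}$, so $\Delta_S\in\cU$ for large $N$. Alternating traces are multiplicative over the coordinates. The $n$th one is therefore zero unless $N\mid n$, and is at most $CN2^{n/N}\lambda'^{n|J|}$ in modulus, with $C$ independent of $N$. Hence $\prod_S\Delta_S^{(-1)^{|S|}}\to1$ in norm as $N\to\infty$. By Lemma \ref{series:30}, we may fix $N$ so that
\[
U_\emptyset=\prod_S(P_S/\Delta_S)^{(-1)^{|S|}}
\]
is a Perron series. If there is no torsion, all $\Delta_S=1$ and $U_\emptyset=U$.

\subsection{Determinants}

For $S\neq\emptyset$, put $U_S=\prod_{S'\supseteq S}(P_{S'}/\Delta_{S'})^{(-1)^{|S'|-|S|}}\in\cU$. By M\"obius inversion,
\begin{equation}
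\label{eq:mob}
P_S/\Delta_S=\prod_{S'\supseteq S}U_{S'}\qquad\text{for all }S\subseteq J.
\end{equation}

Apply Lemma \ref{constr:40} to multiplication by $1\mp z$ on $\Lambda$, with $N$ even. The homology is free. In both degrees the trace of $\gamma^k$ is $(\pm1)^k$ unless $N\mid k$, and it is always at most $3N2^{k/N}$ in modulus.

Given $S\neq\emptyset$, form a vertex with the substitution for $1\mp z$ in one coordinate of $S$ and that for $1-z$ in the other coordinates of $S$. Give it a special loop of length $n$. The trace estimate shows that, as $N\to\infty$, its determinant tends in norm to $1\mp z^n$ in every type contained in $S$. In the other types its determinant is $1$.

By Lemma \ref{series:30}, finitely many such vertices multiply $\Delta_{S'}$ by an arbitrarily good approximation to $U_S$ for all $S'\subseteq S$, and leave the other determinants alone. Do this for every $S\neq\emptyset$. By \eqref{eq:mob}, the new determinants satisfy
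\[
P_S/\Delta_S=u_S\quad(S\neq\emptyset),\qquad P_\emptyset/\Delta_\emptyset=U_\emptyset u_\emptyset,
\]
where all the $u_S\in\cU$ are as close to $1$ as we wish.

Next add a vertex with the circle in every coordinate. It has $H_S=\Z$ for all $S$, and $\omega$ is the projection onto type $\emptyset$. Let its block be $1-u_S$ in each type $S\neq\emptyset$, and $C\sum_{S\neq\emptyset}|1-u_S|$ in type $\emptyset$. Here absolute values are taken coefficientwise, and $C$ is the constant of Lemma \ref{constr:60} for this vertex and the obvious generators. This block is positive. The constant $C$ does not depend on the earlier choices, so the block may be assumed to have very small norm. Now $\Delta_S=P_S$ for $S\neq\emptyset$, and $P_\emptyset/\Delta_\emptyset$ is a Perron series by Lemma \ref{series:30}.

Factor this series as $D(1-b)(1-f)$ by Proposition \ref{series:40}. For each factor $1-z^n$ of $D$, add a point with block $z^n$. Finally write $M_S/T_S=\cok(I-zB_S)$. Add enough vertices carrying circles in all coordinates, with zero blocks, that the rank of $V_S$ is at least the size of $B_S$ for every $S$. We now have \eqref{eq:tor}, all $\Delta_S\in\cU$, and
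\begin{equation}
\label{eq:det}
\Delta_S=P_S\quad(S\neq\emptyset),\qquad(1-b)(1-f)\Delta_\emptyset=P_\emptyset.
\end{equation}

\subsection{Modules}

Let $\alpha:\Z\to V$ and $\beta:V\to\Z$ have as components the maps $\omega$ between a point and the vertices collected so far. Every block of $\alpha\beta$ is $\omega$. For series with coefficients in groups of type-preserving maps, put $\|\delta\|=\sum|\delta_n|r^n$. We will use the following observation repeatedly.

\medskip
\noindent$(*)$ \emph{Let $g\geq0$ be an integer series with $g_n\geq c\nu^n$ for all large $n$, where $c>0$. If $\|\delta\|$ and $\|\delta'\|$ are small enough, then $g\omega+\delta+\delta'/(1-b)$ is positive in every block.}
\medskip

Indeed, as $1/\nu<r$, the $n$th coefficient of $\delta+\delta'/(1-b)$ has word length at most a constant times $(\|\delta\|+\|\delta'\|)\nu^n$. It vanishes for any given finite set of $n$ when the norms are small. So Lemma \ref{constr:60} applies.

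Add one more point, and on $\Z\oplus V$ consider
\[
F=\begin{pmatrix}(1-b)(1-f')&-z^k\beta\\-z^k\alpha&I-\Phi\end{pmatrix},\qquad
f'=f-\frac{z^{2k}\beta(I-\Phi)^{-1}\alpha}{1-b}.
\]
The inverse is taken in type $\emptyset$ modulo torsion, where it has entries in $\cO$. By the estimate proving $(*)$, we may fix $k$ so large that $f'\geq f/2$. Modulo torsion, $F$ has entries in $\cO$. By \eqref{eq:det} and the Schur complement formula, its determinant in each type $S$ is $P_S$.

We claim that there are polynomial matrices $F'$, arbitrarily close to $F$, with cokernel $M_S$ in each type $S$. Work in one type and write $\Z\oplus V=\bar V\oplus V_{\rm tor}$ with $\bar V$ free. The components of $F$ with values in $V_{\rm tor}$ are polynomials, and its component from $V_{\rm tor}$ to $\bar V$ is zero. Leave $F$ unchanged on $V_{\rm tor}$. Apply Proposition \ref{series:20}, with $G=(I-zB_S)\oplus I$, to replace the block on $\bar V$ by a nearby $\bar F'$ with cokernel $M_S/T_S$. Being close to $F$, it involves no negative powers of $z$.

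Lift the quotient map $R\otimes\bar V\to M_S/T_S$ to a map $\psi$ into $M_S$. As $\bar F'$ is injective, $M_S$ is the quotient of $(R\otimes\bar V)\oplus T_S$ by the elements $(\bar F'x,-\psi\bar F'x)$. By \eqref{eq:tor}, it remains to make the component $R\otimes\bar V\to R\otimes V_{\rm tor}\to T_S$ of $F'$ equal to $-\psi\bar F'$. Since $V_{\rm tor}$ is finite, $z^nV_{\rm tor}$ maps onto $T_S$ for every $n$. So this can be done by adding a term $z^n\delta$, with $n$ as large as we like and $\delta$ in the finite group $\operatorname{Hom}(\bar V,V_{\rm tor})$. This proves the claim.

\subsection{Positivity}
\label{real:pos}

We finish with row operations on polynomial matrices, in the manner of \cite{KOR}. Write
\[
F'=\begin{pmatrix}1-b-x&-z^k\beta-\delta_1\\-z^k\alpha-\delta_2&I-\Phi-\delta_3\end{pmatrix},\qquad x=(1-b)f'+\delta_0,
\]
with all $\|\delta_i\|$ small. Here $x$, $\delta_1$, $\delta_2$ and $\Phi+\delta_3$ are polynomials. Put
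\[
g=\frac{x}{z(1-b)},\qquad y=\frac{z^k\alpha+\delta_2}{1-b}.
\]
By $(*)$ and its proof, we may assume that $zg\geq f/4$ and that the following series are positive, without constant terms:
\begin{equation}
\label{eq:pos}
y,\qquad z^kg\beta+\delta_1/z,\qquad\delta_3+z^ky\beta.
\end{equation}
We may also assume $\|\delta_2\|<r^k$, so that $y$ begins with $z^k\alpha$.

Add a second point and form
\[
\begin{pmatrix}1-b&-z&-z^k\beta\\-x/z&1&-\delta_1/z\\-z^k\alpha-\delta_2&0&I-\Phi-\delta_3\end{pmatrix}.
\]
Adding $z$ times the second row to the first shows that this has the same cokernel as $F'$.

Let $L$ be large, and in particular larger than the degree of $F'$ and the lengths of the special loops. Let $g_L,y_L$ be the truncations of $g,y$ to degrees at most $L$. Add $g_L$ times the first row to the second, and $y_L$ times the first row to the third. The series $(g-g_L)(1-b)=x/z-g_L+bg_L$ has no terms of degree at most $L$. So it equals $[bg_L]_{>L}$, the part of $bg_L$ in higher degrees. The same holds for $y$. The new matrix is therefore $I-A$, where
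\[
A=\begin{pmatrix}b&z&z^k\beta\\ [bg_L]_{>L}&zg_L&z^kg_L\beta+\delta_1/z\\ [by_L]_{>L}&zy_L&\Phi+\delta_3+z^ky_L\beta\end{pmatrix}.
\]
The lower two entries of the last column are the truncations, at degree $L+k$, of the second series in \eqref{eq:pos} and of $\Phi$ plus the third. Hence $A$ is the sum of the special loops and a positive polynomial matrix without constant term.

Realize each positive coefficient of $z^n$ by edges of length $n$ with full substitutions, using a single edge for a coefficient $\omega$. Every long path contains a full edge or runs many times round one special loop. So we have a tile system, with matrix $A$ and $\cok(I-A_S)\cong M_S$.

There are full edges from the first point to every vertex of $V$ and to the second point, from every vertex of $V$ to the second point, and from the second point to the first. A full edge joins every tuple of tiles at its initial vertex to every tuple at its terminal vertex. Tuples at the intermediate vertices of subdivided edges have predecessors and successors, by fullness or regularity. So the graph presenting $\Sigma_{0,0}$ is irreducible. The loops given by $b$ have coprime lengths, so it is primitive, and its factor $X$ is mixing. This completes the proof of Theorem \ref{real:10}. \qed

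\subsection{Consequences}

\begin{cor}
\label{real:20}
Any stationary modules $M_k$, $k\neq0$, all but finitely many zero, are the homology in non-zero degrees of a mixing Smale space.
\end{cor}

\begin{proof}
Take $M_0=R/(1-mz)$. For $m\geq4$ its contribution to the sum in (A3) is at least $m^n/2$. The other modules contribute at most $Cn\rho^n$ in modulus, for fixed $C$ and $\rho$. So the sequence is admissible for large $m$.
\end{proof}

\begin{cor}
\label{real:30}
Let $B$ be a square integer matrix with a simple positive eigenvalue exceeding the moduli of all the others. If $\sum_{d\mid n}\mu(n/d)\tr B^d\geq0$ for all $n\geq1$, then $B$ is shift equivalent over $\Z$ to a primitive matrix.
\end{cor}

\begin{proof}
Two integer matrices $A,B$ are shift equivalent over $\Z$ exactly when $\cok(I-zA)\cong\cok(I-zB)$; see \cite[Section 2]{BS}. If the leading eigenvalue exceeds $1$, apply the construction with $J=\emptyset$ and $M_0=\cok(I-zB)$. The subdivided graph $\Gamma$ is primitive and has this cokernel. Otherwise, as the product of the non-zero eigenvalues is an integer, the only non-zero eigenvalue is $1$. Then $\cok(I-zB)=R/(1-z)$, and the matrix $(1)$ serves.
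\end{proof}

Over $\Z$, shift equivalence implies strong shift equivalence, by results of Effros and Williams (see \cite[Section 2]{BS}). So the strong form of the conjecture holds over $\Z$ as well. The proof did not use the theorem of \cite{KOR}, which it therefore recovers.

\section{$C^*$-algebras and $K$-theory}
\label{k}

Let $U(X)$ be the $C^*$-algebra of unstable equivalence, reduced to the stable sets of a finite invariant set, as in \cite{Pu:bin}. The automorphism induced by $\varphi$ makes its $K$-groups into $R$-modules.

\begin{thm}
\label{k:10}
A pair of $R$-modules is $(K_0(U(X)),K_1(U(X)))$ for some infinite mixing Smale space $X$ with totally disconnected stable sets if and only if it is admissible when placed in degrees $0$ and $1$.
\end{thm}

\begin{proof}
For such $X$, Proietti and Yamashita \cite[Theorem A]{PY2} construct a convergent spectral sequence
\[
E^2_{pq}=H^s_p(X)\otimes K_q(\C)\ \Longrightarrow\ K_{p+q}(U(X)).
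\]
It is built functorially from the unstable groupoid and the open subgroupoid given by an $s$-bijective cover by a shift of finite type. The map $\varphi$ preserves both, so it is a spectral sequence of $R$-modules.

Thus $K_i$ has a finite filtration by subquotients of the $H^s_p$ with $p\equiv i\pmod2$, and it is stationary. The differentials change parity, so they preserve the alternating multiplicity of each eigenvalue. Hence (A2) and (A3) pass from the homology to $(K_0,K_1)$.

Conversely, realize an admissible pair as $(H^s_0,H^s_1)$ by Theorem \ref{real:10}, with all other homology zero. There is then no room for a differential or an extension, and $K_i\cong H^s_i$ for $i=0,1$.
\end{proof}

Theorem \ref{real:10} makes no assumption on the stable sets, but our proof of necessity in Theorem \ref{k:10} does. This leaves the following open.

\begin{ques}
Is the pair $(K_0(U(X)),K_1(U(X)))$ admissible for every infinite mixing Smale space?
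\end{ques}

\end{document}
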